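# On the spectral function of magnetic Laplacians and contact sub-Laplacians

Claude

*Autonomous unpublished manuscript*

**Abstract.** The magnetic Laplacians on the powers of a line bundle with non degenerate curvature are the Fourier modes of one operator on a contact manifold. We study such operators on any closed contact manifold of dimension $d=2n+1$, assuming neither spectral gaps nor symmetries. We prove the pointwise Weyl law with remainder $O(\lambda^n\log\lambda)$. This exponent is optimal, and is the same as for an elliptic operator in dimension $d$. We also prove the spectral multiplier theorem with the optimal threshold $d/2$. Non degeneracy cannot be dropped: we give step two Carnot groups on which the threshold is larger than $d/2$.

## 1 Introduction

Let $L$ be a Hermitian line bundle with a connection of non degenerate curvature over a closed Riemannian manifold $M^{2n}$, and let $\Delta_k=\frac12\nabla^*\nabla+kV$ act on the sections of $L^k\otimes A$. Demailly [De] found the leading term of the counting function of $\Delta_k$ for large $k$. Charles [Ch] set out to describe the remainder, both globally and at each point. He did so when the Landau levels leave gaps: the eigenvalues then form clusters, counted by Riemann–Roch numbers. For a general field the levels overlap and cross, and this description is lost.

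Taken together, the $\Delta_k$ are the Fourier modes of a hypoelliptic operator on the circle bundle of $L$, as in [GU]. We determine the size of the remainder in the pointwise Weyl law of this operator, with no gap assumption. The circle action plays no role, so the result holds on every closed contact manifold.

The leading term of the Weyl law is governed by the Hausdorff dimension $Q=2n+2$. We will see that the remainder and the functional calculus are governed by the topological dimension $2n+1$.

### 1.1 The operators

Let $Y$ be a closed manifold of dimension $d=2n+1$ with a contact distribution $\mathcal C$, a smooth positive density $\mu$ and a Hermitian vector bundle $A$ of rank $r$. Choose a metric on $\mathcal C$ and a connection on $A$, and let $\nabla_{\mathcal C}$ be the covariant derivative along $\mathcal C$. We consider a formally self-adjoint operator $\Delta$ on $C^\infty(Y,A)$ such that:

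**(A)** Locally $\Delta=\sum_{|I|\le2}a_IX^I$, where $X_1,\dots,X_{2n}$ is a frame of $\mathcal C$ and the $a_I$ are smooth matrices.

**(B)** $\langle\Delta u,u\rangle\ge c\|\nabla_{\mathcal C}u\|^2-C\|u\|^2$ for some $c,C>0$.

Such an operator is subelliptic [KN], so it has an orthonormal basis of smooth eigensections $\Psi_j$, with eigenvalues $\lambda_j\to\infty$. Here are three examples.

1. The scalar sub-Laplacian $\frac12d_{\mathcal C}^*d_{\mathcal C}$ of any metric on $\mathcal C$.
2. The Kohn Laplacian on $(0,q)$-forms of a CR manifold with non degenerate Levi form of signature $(n_+,n_-)$, for $q\ne n_\pm$.
3. The operator $\bigoplus_{k\in\mathbb Z}\Delta_k=\frac12\nabla_{\mathcal C}^*\nabla_{\mathcal C}+V\frac1i\partial_\theta$ on the unit circle bundle of $L^*$. Let $\pm iB_1(x),\dots,\pm iB_n(x)$, with $B_i>0$, be the eigenvalues of the magnetic field relative to the metric. By the Bochner–Kodaira formula, (B) holds when $\|V(x)\|<\frac12\sum B_i(x)$ on $M$.

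### 1.2 Pointwise data

Freezing the second order coefficients of $\Delta$ at $y$ gives a homogeneous left invariant operator $P_0$ on the Heisenberg group. Let $c(y)$ be the trace of the Schwartz kernel of $1_{[0,1]}(P_0)$ at $(0,0)$, the Haar measure being normalised by $\mu(y)$.

In the third example, let $\mu$ be the product of the Liouville measure by $d\theta$, and let $V_j$ be the eigenvalues of $V$. For $y$ above $x$, the Fourier transform along the centre gives
$$c(y)=\frac{Z(x)}{(n+1)(2\pi)^{n+1}},\qquad Z(x)=\sum_{\pm}\sum_{\alpha\in\mathbb N^n}\sum_{j=1}^r\Big(\sum_iB_i(x)\big(\alpha_i+\tfrac12\big)\pm V_j(x)\Big)^{-n-1}.$$

### 1.3 Weyl laws

Set $N(y,\lambda)=\sum_{\lambda_j\le\lambda}|\Psi_j(y)|^2$.

**Theorem 1.1.** *Under (A) and (B), as $\lambda\to\infty$,*
$$N(y,\lambda)=c(y)\lambda^{n+1}+O(\lambda^n\log\lambda)$$
*uniformly with respect to $y\in Y$.*

Integrating over $Y$ gives the same remainder for the counting function. Taking differences gives $\|\Psi_j\|_\infty^2=O(\lambda_j^n\log\lambda_j)$. In the magnetic case we obtain the following.

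**Corollary 1.2.** *Assume that the curvature of $L$ is non degenerate and that $\|V\|<\frac12\sum B_i$. Let $N_k(x,\lambda)$ be the spectral function of $\Delta_k$ for the Liouville measure. Then, uniformly on $M$,*
$$\sum_{k\in\mathbb Z}N_k(x,\lambda)=\frac{Z(x)}{(n+1)(2\pi)^n}\lambda^{n+1}+O(\lambda^n\log\lambda).$$

The exponent cannot be improved, and the logarithm cannot be entirely removed. On the standard flat torus with $B_i=1$ and $V=0$, the operator $\Delta_k$ has the eigenvalues $k(m+\frac n2)$, with multiplicity $k^n\binom{m+n-1}{n-1}$. If $2\lambda=p!$, each $m$ with $2m+n\le p$ contributes at least $c\lambda^n/(m+1)$ to the multiplicity of $\lambda$. So the counting function has jumps larger than $c\lambda^n\log\log\lambda$.

We do not know the optimal factor between $\log\log\lambda$ and $\log\lambda$. Corollary 1.2 concerns the sum over $k$, and we claim no new remainder for an individual $\Delta_k$.

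### 1.4 Spectral multipliers

The estimates behind Theorem 1.1 also control the Schwartz kernel of $F(\Delta)$ for a function $F$ of limited regularity.

**Theorem 1.3.** *Assume (A) and (B), and let $\gamma>d/2$.*

1. *For $F$ supported in $[\frac12,2]$ and $\lambda\ge1$, we have $\|F(\Delta/\lambda)\|_{L^1\to L^1}\le C\|F\|_{H^\gamma}$.*
2. *Let $\Delta$ be a scalar sub-Laplacian and $0\neq\eta\in C_c^\infty(\frac12,2)$. If $F$ is bounded and $\sup_{\lambda>0}\|\eta F(\lambda\,\cdot)\|_{H^\gamma}<\infty$, then $F(\Delta)$ is of weak type $(1,1)$ and bounded on $L^p$ for $1<p<\infty$.*

By [MMN], the threshold $d/2$ cannot be lowered for any sub-Laplacian. Whether it always suffices, at least on Carnot groups of step two, is a well known question, discussed in [MM] and [MMN]. Once the magnetic field is allowed to degenerate, the answer is negative.

**Theorem 1.4.** *For each $n\ge1$ there is a Carnot group of step two and dimension $d=6n+4$ whose sub-Laplacian satisfies, for some $\psi\in C_c^\infty(0,\infty)$ and all large $T$,*
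$$\|e^{iT\Delta}\psi(\Delta)\|_{L^1\to L^1}\ge cT^{4n}.$$
*On this group both assertions of Theorem 1.3 fail for $\gamma<4n$.*

Note that $4n>d/2$ as soon as $n\ge3$.

### 1.5 Comparison with earlier results

Theorem 1.1 is the contact counterpart of Hörmander's theorem [Hö], whose remainder is $O(\lambda^{(d-1)/2})$. The leading term goes back to Métivier [Mé] and Menikoff–Sjöstrand [MeS]; see also [CHT]. Melrose [Me] analysed the wave equation in dimension three, and Savale [Sa] obtained the remainder $O(\lambda^{(Q-1)/2})$ on quasi-contact four-manifolds. Ours is smaller by almost half a power. Strichartz [St] treated the counting function of Heisenberg manifolds, where the spectrum is explicit.

Ivrii [Iv] has a method for sharp counting asymptotics of operators with symplectic characteristics, and the integrated form of Theorem 1.1 may be covered by it. The pointwise law is, to our knowledge, new. For a single $\Delta_k$, Kordyukov [Ko] removed the gap assumption of [Ch] for smooth functions of $k^{-1}\Delta_k$.

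General theory gives multiplier theorems with the threshold $Q/2$ [DOS]. The threshold $d/2$ is due to Seeger–Sogge [SS] for elliptic operators, to Müller–Stein [MS] and Hebisch [He] on the Heisenberg group, and to Cowling–Klima–Sikora [CKS] on the CR spheres. We know of no earlier result for general contact metrics, and of no earlier example with threshold larger than $d/2$.

Several of our tools are borrowed. The dilation argument is Mourre's [Mo], and Lemma 2.2 is a form of the velocity estimates of [HSS]. The comparison with a non trapping model follows an idea of Popov–Shubin [PS]. Lower bounds for multipliers through explicit Landau levels appear in [MM].

### 1.6 Outline of the paper

In Section 2 we replace $\Delta$ near a point by an operator on the Heisenberg group. The key observation is that a contact vector field commutes with $\Delta$ up to an operator bounded by $\Delta$. This substitutes for a normal form, so crossings of Landau levels never enter.

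In Section 3 we split the Dirac mass into pieces which, at energy $\lambda$, correspond to the Landau levels of index about $K$. Such a piece has spectral density $O(\lambda^n/K)$ and stays in the chart during a time of order $1/K$. So each dyadic value of $K$ contributes $O(\lambda^n)$ to the remainder. The three theorems are proved in Sections 4, 5 and 6. Two standard lemmas are postponed to Section 7.

## 2 The model operator

### 2.1 The Heisenberg group

Let $\mathbb H=\mathbb R^{2n}\times\mathbb R$, with points $q=(x,s)$. Set $X_j=\partial_{x_j}+\frac12(Jx)_j\partial_s$, where $J$ is the standard symplectic matrix, and $X_0=1$. The operator $Z=\frac1i\partial_s$ commutes with the $X_j$, and their brackets are multiples of $Z$. Define
$$\rho_h(x,s)=(hx,h^2s),\qquad U_hu=|h|^{Q/2}u\circ\rho_h,\qquad \langle q\rangle=(1+|x|^4+s^2)^{1/4}.$$
Then $U_{e^\theta}=e^{i\theta D}$ with $iD=x\cdot\partial_x+2s\partial_s+Q/2$. The derivatives $X^I\langle q\rangle$ are bounded for $|I|\ge1$.

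For $m\in\mathbb N$, let $S^m$ be the space of $\mathbb C^r$-valued functions with $\|u\|_m^2=\sum_{|I|\le m}\|X^Iu\|^2<\infty$, and let $S^{-m}$ be its dual. Summing the local Sobolev inequality along the $s$-axis gives, for large $m$,
$$|u(0)|^2+\int|u(0,s)|^2ds\le C\|u\|_m^2.\tag{1}$$

We call $P=\sum_{i,j=0}^{2n}X_i^*a_{ij}X_j$ *admissible* if $a_{ij}^*=a_{ji}$, all the $X^Ia_{ij}$ are bounded, and $\langle(P+1)u,u\rangle\ge c\|u\|_1^2$. The next lemma is uniform in these bounds.

**Lemma 2.1.** *Let $P$ be admissible, $m$ an odd integer and $l\in\mathbb N$. The norms $\|u\|_m$ and $\|(P+1)^{m/2}u\|$ are equivalent. For bounded $z\notin\operatorname{sp}P$,*
$$\|\langle q\rangle^l(P-z)^{-1}\langle q\rangle^{-l}\|_{S^m\to S^{m+2}}\le C\operatorname{dist}(z,\operatorname{sp}P)^{-l-1}.$$

For $f\in C_c^\infty(\mathbb R)$, let $\tilde f_N$ be an almost analytic extension of $(E+1)^Nf(E)$. The Helffer–Sjöstrand formula reads
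$$f(P)=\frac1\pi\int\bar\partial\tilde f_N(z)\,(P-z)^{-1}(P+1)^{-N}\,d\Re z\,d\Im z.\tag{2}$$
Hence $\langle q\rangle^lf(P)\langle q\rangle^{-l}$ is bounded from $S^{-m}$ to $S^m$ for all $m,l\in\mathbb N$. Suppose that the $a_{ij}$ depend on a parameter $\theta$, with all $\partial_\theta^pX^Ia_{ij}$ bounded. Then (2) also shows that $f(P):S^{-m}\to S^m$ is smooth in $\theta$.

### 2.2 Freezing and rescaling

Fix $y\in Y$. By the Darboux theorem there is a chart centred at $y$ which sends $\mathcal C$ to the span of $X_1,\dots,X_{2n}$. After a dilation, we may assume that the density of $\mu$ at the origin is $1$. Finitely many charts and their left translates suffice for all $y$, so every estimate below is uniform in $y$.

Trivialise $A$ unitarily and conjugate by the square root of the density of $\mu$. Then $\Delta=\sum X_i^*a_{ij}X_j$ with $a_{ij}^*=a_{ji}$. Put $a_{ij}^0=a_{ij}(0)$ if $i,j\ge1$, and $a^0_{ij}=0$ otherwise. Applying (B) to dilates of a test function shows that $P_0=\sum X_i^*a_{ij}^0X_j$ satisfies $\langle P_0u,u\rangle\ge c\sum_{j\ge1}\|X_ju\|^2$.

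Let $\chi_0\in C_c^\infty(\mathbb H)$ equal $1$ near $0$, and let $r_0$ be small. Define
$$\tilde a_{ij}=a^0_{ij}+(\chi_0\circ\rho_{1/r_0})(a_{ij}-a_{ij}^0),\qquad P_h=\sum h^{e_{ij}}X_i^*(\tilde a_{ij}\circ\rho_h)X_j,$$
where $e_{ij}$ is the number of zeros among $i,j$. Then $P_1=\Delta$ on a neighbourhood $\Omega$ of $0$, and
$$U_tP_hU_t^{-1}=t^{-2}P_{th}\qquad(t\ne0).\tag{3}$$

For $i,j\ge1$, both $\tilde a_{ij}-a_{ij}^0$ and $(x\cdot\partial_x+2s\partial_s)\tilde a_{ij}$ are $O(r_0)$. So, as quadratic forms on $S^1$,
$$P_h-P_0=O(r_0+|h|),\qquad h\partial_hP_h=O(r_0+|h|).\tag{4}$$
In particular $P_h$ is uniformly admissible for small $r_0$ and $h$.

### 2.3 Commutators

Let $B$ be self-adjoint. A bounded operator $\Theta$ is *$B$-smooth* if $\Theta_\theta=e^{i\theta B}\Theta e^{-i\theta B}$ is smooth in $\theta$ for the operator norm. When there are parameters, we require uniform bounds on the derivatives.

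For such an operator,
$$1_I(B)\,\Theta\,1_{I'}(B)=O(R^{-\infty})\quad\text{if }\operatorname{dist}(I,I')\ge R.\tag{5}$$
To see this, choose a Schwartz function $\kappa$ with $\hat\kappa$ supported in $(-1,1)$ and equal to $1$ near $0$. The operator $\int R\kappa(R\theta)\Theta_\theta\,d\theta$ equals $\Theta+O(R^{-\infty})$, and for it the left side of (5) vanishes.

If $H$ is self-adjoint and $B$-smooth, the $j$-th derivative of $e^{-itH_\theta}$ in $\theta$ is $O((1+|t|)^j)$. Therefore
$$\|B^Ne^{-itH}u\|\le C\sum_{j=0}^N(1+|t|)^j\|B^{N-j}u\|.\tag{6}$$

**Lemma 2.2.** *Let $H,G$ be commuting, self-adjoint, $B$-smooth operators with $G(i[H,B]-a)G\ge0$ for some $a\in\mathbb R$. Let $u=Gu$ with $\|u\|\le1$. Then for $b\in\mathbb R$, $R\ge1$ and $0\le t\le R^{3/2}$,*
$$\|1(B\le b+at-R)e^{-itH}u\|\le C_N\big(\|1(B\le b)u\|+R^{-N}\big).$$

Apply this to $\pm H$ and $\pm B$, with $G=1$ and $a=-\|[H,B]\|$. We obtain the following *speed bound*. If $u$ has its $B$-spectrum in an interval $I$ up to $O(R^{-\infty})$, and $|t|\le2R$, then $e^{-itH}u$ has its $B$-spectrum in $I+[-CR,CR]$ up to $O(R^{-\infty})$. Here $C$ depends only on $\|[H,B]\|$.

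**Lemma 2.3.** *For $f\in C_c^\infty(\mathbb R)$, the operator $f(P_h)$ is $B$-smooth, uniformly in $h$, in the following cases:*

1. *$B=D$;*
2. *$B=\langle q\rangle$;*
3. *$B=U_hB_WU_h^{-1}$, where $W$ is $\partial_s$ or a compactly supported contact vector field, and $e^{i\theta B_W}$ is the action of its flow on half-densities.*

*The conjugated family is even smooth near $\theta=0$ with values in the operators $S^{-m}\to S^m$.*

*Proof.* By (2), it suffices to check that $e^{i\theta B}P_he^{-i\theta B}$ is admissible for small $\theta$, with coefficients uniformly smooth in $\theta$. In case 1 it is $e^{-2\theta}P_{he^\theta}$. In case 2, each $X_j$ with $j\ge1$ is replaced by $X_j-i\theta(X_j\langle q\rangle)$.

In case 3 the flow preserves the span of $X_1,\dots,X_{2n}$. So it transforms $P_1$ into $\sum X_i^*a^\theta_{ij}X_j$, where $a_{ij}^\theta$ is smooth in $(\theta,q)$ and constant outside a compact set. The rescaled coefficients are $h^{e_{ij}}a_{ij}^\theta\circ\rho_h$. ∎

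Let $H=f_0(P_h)$, where $f_0\in C_c^\infty(\mathbb R)$ is real and $f_0(E)=E$ on $[\frac18,8]$. Let $G=g(P_h)$, where $g\in C_c^\infty(\frac18,8)$ is real and equals $1$ on $[\frac14,4]$. Differentiating the conjugates of the identity $(P_h-H)G=0$ gives $G[H,D]G=G[P_h,D]G$. By (3) and (4),
$$G\,i[H,D]\,G=G(2P_h-h\partial_hP_h)G\ge\tfrac18G^2\tag{7}$$
for small $r_0$ and $h$. We now fix $r_0$.

## 3 Spectral estimates

### 3.1 Frequency decomposition

Let $h>0$ be small. The letter $K$ will run over the powers of two from $1$ to $K_*$, where $K_*\le h^{-1}<2K_*$. Choose $\phi\in C_c^\infty(-2,2)$ equal to $1$ on $[-1,1]$, and set
$$\varphi_1(\sigma)=1-\phi(2\sigma),\qquad\varphi_K(\sigma)=\phi(K\sigma)-\phi(2K\sigma)\ \ (1<K<K_*),\qquad\varphi_{K_*}(\sigma)=\phi(K_*\sigma).$$
These functions add up to $1$. For $K<K_*$, the function $\varphi_K$ is supported in $|\sigma|\ge1/(2K)$.

Let $\delta$ be the Dirac mass at $0$ times a unit vector of $\mathbb C^r$. Fix a real $\psi\in C_c^\infty(\frac14,4)$ equal to $1$ on $[\frac12,2]$. Define
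$$\delta_K=\varphi_K(Z)\delta,\qquad u_K=\psi(P_h)\delta_K.$$
Note that $e^{-itP_h}u_K=e^{-itH}u_K$.

**Proposition 3.1.** *For every $j$,*
$$\|D^ju_K\|\le C_jK^{-1/2},\qquad\|\langle q\rangle^ju_K\|\le C_jK^{j/2}.\tag{8}$$
*The spectral measure of $u_K$ for $P_h$ has a smooth density, which is $O(1/K)$ in every $C^j$ norm. The same statements hold for $u_{\ge K}=\sum_{K'\ge K}u_{K'}$.*

*Proof.* For $K>1$, the distribution $\delta_K$ is carried by the $s$-axis, where it is the inverse Fourier transform of $\varphi_K$. This function has $L^2$ norm $O(K^{-1/2})$ and decays at the scale $K$. By (1),
$$\|\delta_K\|_{-m}\le CK^{-1/2},\qquad\|\langle q\rangle^j\delta_K\|_{-m}\le CK^{j/2}.$$
Since $U_t\delta_K=t^{-Q/2}\varphi_K(t^{-2}Z)\delta$, the first bound also holds for $D^j\delta_K$. For $K=1$ and for the sums, write $\delta_1=\delta-\phi(2Z)\delta$ and $\sum_{K'\geq K}\delta_{K'}=\phi(KZ)\delta$ or $\delta$. Now (8) follows from Lemmas 2.1 and 2.3.

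For large $t$, apply Lemma 2.2 with $B=D$, $a=\frac18$, $R=at/4$ and $b=-R$. This is allowed by (7). Together with (8), it shows that $1(D\le2R)e^{-itH}u_K$ and $1(D>2R)u_K$ are both $K^{-1/2}O(t^{-\infty})$. Hence
$$\langle e^{-itP_h}u_K,u_K\rangle=K^{-1}O(|t|^{-\infty}),$$
and Fourier inversion concludes the proof. ∎

### 3.2 The spectral function of the model

Define the measure $\nu_h$ by $\nu_h(f)=\langle f(P_h)\delta,\delta\rangle$.

**Proposition 3.2.** *We have $\nu_h(-\infty,1]=\nu_0(-\infty,1]+O(h^2)$.*

*Proof.* By Taylor's formula, $P_h-P_0=hP'+h^2P''+h^3P'''_h$. The coefficients of these operators and their derivatives grow at most polynomially, uniformly in $h$. Iterate the resolvent identity three times in each factor of (2), and use the weighted bounds of Lemma 2.1. For $f$ supported in a fixed compact set, we get
$$\nu_h(f)=\nu_0(f)+h\nu'(f)+h^2\nu''(f)+O(h^3\|f\|_{C^N})\tag{9}$$
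for some $N$ and some distributions $\nu',\nu''$.

By (3) with $t=-1$, we have $\nu_{-h}=\nu_h$, so $\nu'=0$. By (3) with $t>0$, we have $\nu_{th}(f)=t^Q\nu_h(f(t^2\cdot))$. So $\nu_0$ and $\nu''$ are homogeneous, and on $(0,\infty)$ they are multiples of $E^n$ and $E^{n-1}$.

Thus $\psi^2(\nu_h-\nu_0-h^2\nu'')$ is $O(h^3)$ in some Sobolev space of negative order. By Proposition 3.1 for $u_{\geq1}$, it is bounded in every Sobolev space of positive order. By interpolation it is $O(h^2)$ in $L^2$.

On $[-1,\infty)$, write
$$1_{(-\infty,1]}=f_1+\psi^21_{(-\infty,1]},\qquad f_1\in C_c^\infty(\mathbb R).\tag{10}$$
The first term is handled by (9), and the second by the $L^2$ bound. ∎

### 3.3 Confinement

Choose $\chi\in C_c^\infty(\Omega)$ equal to $1$ near $0$. Choose $\zeta\in C_c^\infty(\mathbb H\setminus\{0\})$ equal to $1$ near $\operatorname{supp}d\chi$, and set $\zeta_h=\zeta\circ\rho_h$.

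**Proposition 3.3.** *There is $\epsilon\in(0,\frac14]$ with the following property. Set $T_K=\epsilon/(h^2K)$. For $|t|\le T_K$, the vector $w=e^{-itP_h}u_K$ satisfies*
$$\zeta_hw=O(h^\infty),\qquad\text{and, if }K<K_*,\qquad1\big(|Z|\le\tfrac1{3K}\big)w=O(h^\infty).$$

*Proof.* Let first $K=K_*$, so that $|t|\le2\epsilon/h$. By (8), $u_K$ is $O(h^\infty)$ where $\langle q\rangle\ge\epsilon/h$. By the speed bound for $B=\langle q\rangle$, $w$ is $O(h^\infty)$ where $\langle q\rangle\ge C\epsilon/h$. For small $\epsilon$ this region contains $\operatorname{supp}\zeta_h$.

Now let $K<K_*$, and put $\varrho=1/(h^2K)\ge1/h$.

*Step 1: the vertical frequency stays large.* The operator $B_0=h^{-2}Z$ is the one attached to $\partial_s$ in Lemma 2.3. The distribution $\delta_K$ has its $B_0$-spectrum in $\{|B_0|\ge\varrho/2\}$. Since $e^{i\theta B_0}$ is unitary on every $S^m$, (5) applies to $\psi(P_h):S^{-m}\to L^2$. So $u_K$ has its spectrum in $\{|B_0|\ge2\varrho/5\}$ up to $O(h^\infty)$.

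Apply the speed bound with $R=\epsilon\varrho$ to the two half lines separately. For small $\epsilon$ we get $1(|B_0|\le\varrho/3)w=O(h^\infty)$, which is the second assertion.

*Step 2: the momenta supported away from the origin stay small.* Every tangent vector is the value of the contact vector field of some Hamiltonian, which can be taken with small support. So there are contact vector fields $W_1,\dots,W_l$, compactly supported in $\mathbb H\setminus\{0\}$, which span the tangent space at each point of $\operatorname{supp}\zeta$. Let $B_1,\dots,B_l$ be the corresponding operators of Lemma 2.3. On $\operatorname{supp}\zeta_h$,
$$B_0=\sum_{i\ge1}b_iB_i+b_0,\tag{11}$$
with uniformly bounded functions $b_i$.

Let $i\ge1$. By (8), $u_K$ is $O(h^\infty)$ on $\rho_h^{-1}(\operatorname{supp}W_i)$, and $e^{i\theta B_i}$ acts trivially outside this set. So $1(|B_i|\ge1)u_K=O(h^\infty)$. By the speed bound, $1(|B_i|\ge C\epsilon\varrho)w=O(h^\infty)$, with $C$ independent of $\epsilon$.

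*Step 3: conclusion.* Multiplication by $\zeta_h$ is $B_i$-smooth for $0\le i\le l$. By (5), the vector $w'=\zeta_hw$ has the spectral localisations of Steps 1 and 2, with $\varrho/4$ in place of $\varrho/3$ and with a larger $C$. Moreover $w$ is bounded in every $S^m$, so $\|B_i^2w'\|=O(h^{-N})$ for some $N$. Hence $\|B_iw'\|\le C\epsilon\varrho\|w'\|+O(h^\infty)$ for $i\ge1$. By (11),
$$\tfrac14\varrho\|w'\|\le\|B_0w'\|+O(h^\infty)\le C(\epsilon\varrho+1)\|w'\|+O(h^\infty).$$
For small $\epsilon$ and $h$, this gives $w'=O(h^\infty)$. ∎

### 3.4 Globalisation

Let $\iota=\chi U_h^{-1}$, viewed through the chart as a map into the sections of $A$ over $Y$. Then $\iota\delta$ is $h^{Q/2}$ times the Dirac mass at $y$ in the chosen direction. The operator
$$\mathcal R=h^2\Delta\,\iota-\iota P_h$$
has order one and is supported in $\rho_h^{-1}(\operatorname{supp}d\chi)$. Define $v_K=\psi(h^2\Delta)\iota\delta_K$.

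**Proposition 3.4.**

1. *For $f\in C_c^\infty(\mathbb R)$, we have $f(h^2\Delta)\iota\delta_K=\iota f(P_h)\delta_K+O(h^\infty)$ in $C^\infty(Y,A)$.*
2. *For $|t|\le T_K$, we have $e^{-ith^2\Delta}v_K=\iota e^{-itP_h}u_K+O(h^\infty)$ in $L^2$.*
3. *For $|t|\le\max(T_K,T_{K'})$,*
$$\langle e^{-ith^2\Delta}v_K,v_{K'}\rangle=\langle e^{-itP_h}u_K,u_{K'}\rangle+O(h^\infty).\tag{12}$$

*Proof.* We have
$$(h^2\Delta-z)^{-1}\iota-\iota(P_h-z)^{-1}=-(h^2\Delta-z)^{-1}\mathcal R(P_h-z)^{-1}.$$
On the support of $\mathcal R$ we have $\langle q\rangle\ge c/h$, whereas $\|\langle q\rangle^l\delta_K\|_{-m}\le Ch^{-l/2}$. By Lemma 2.1, for every $l$, the distribution $\mathcal R(P_h-z)^{-1}\delta_K$ is $O(h^{l/2-C}|\Im z|^{-l-1})$ in a fixed Sobolev space of $Y$.

By subellipticity, each Sobolev norm is dominated by a norm $\|(\Delta+C)^Nu\|$, and conversely. So the Helffer–Sjöstrand formula gives assertion 1 in some negative Sobolev norm. Both terms are polynomially bounded in $h^{-1}$ in every Sobolev norm, so interpolation gives it in $C^\infty$.

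The vector $w=e^{-itP_h}u_K$ is bounded in every $S^m$. By Proposition 3.3 and interpolation, $\mathcal Rw=O(h^\infty)$. Assertion 2 follows by Duhamel's formula.

For assertion 3 we may assume $K\le K'$, by symmetry. It then follows from assertions 1 and 2, because $\iota^*\iota u_{K'}=u_{K'}+O(h^\infty)$ by (8). ∎

Choose a Schwartz function $\kappa\ge1_{[0,1]}$ with $\hat\kappa$ supported in $[-1,1]$. By (12) and Proposition 3.1,
$$\langle\kappa(T_K(h^2\Delta-E))v_K,v_K\rangle\le C/(KT_K)+O(h^\infty)\le Ch^2,$$
uniformly in $E$. So for any Borel function $f$,
$$\|f(h^2\Delta)v_K\|^2\le Ch^2\sum_{j\in\mathbb Z}\ \sup_{[j/T_K,(j+1)/T_K]}|f|^2.\tag{13}$$
The same bound holds for $f(P_h)u_K$.

## 4 Proof of Theorem 1.1

Let $\lambda=h^{-2}$, and set
$$\mathsf A=P_h-1,\qquad\mathsf A'=h^2\Delta-1,\qquad u=\sum u_K,\qquad v=\sum v_K.$$
We will prove that
$$\langle1(\mathsf A'\le0)v,v\rangle-\langle1(\mathsf A\le0)u,u\rangle=O(h^2|\log h|).\tag{14}$$

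This implies the theorem. Indeed, by (10), (14) and Propositions 3.4 and 3.2,
$$\langle1(h^2\Delta\le1)\iota\delta,\iota\delta\rangle=\nu_0(-\infty,1]+O(h^2|\log h|).$$
Summing over an orthonormal basis of $\mathbb C^r$ gives $h^QN(y,h^{-2})=c(y)+O(h^2|\log h|)$.

*Step 1: decomposition of the step function.* Write $1_{(-\infty,0]}=\frac12(1-\Sigma)$, where $\Sigma$ is the sign function with $\Sigma(0)=-1$. Let $\kappa$ be an even Schwartz function with integral $1$ and with $\hat\kappa$ supported in $[-1,1]$. Put $\Sigma_K(\sigma)=(\Sigma*\kappa)(T_K\sigma)$. Then
$$\Sigma=\Sigma_{K_*}+\sum_{1/2\le K<K_*}\theta_K,\qquad\theta_{1/2}=\Sigma-\Sigma_1,\qquad\theta_K=\Sigma_K-\Sigma_{2K}\ \ (K\ge1).$$
With $T_{1/2}=2T_1$, we have
$$|\theta_K(\sigma)|\le C(1+T_K|\sigma|)^{-4},\qquad\text{and for }K\ge1,\quad|\theta_K(\sigma)|\le CT_K|\sigma|.\tag{15}$$
In particular $\sum|\theta_K|\le C$. For $K\ge1$, the function $\hat\theta_K$ is bounded by $C/T_K$ and supported in $[-T_K,T_K]$.

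Let $\mathcal D(t)=\langle e^{it\mathsf A'}v,v\rangle-\langle e^{it\mathsf A}u,u\rangle$. By (12), $\mathcal D(t)=O(h^\infty)$ for $|t|\le T_{K_*}$. Also $\Im\mathcal D(t)=O(|t|)$, because the spectral supports are bounded. Now $\Sigma_{K_*}(\sigma)$ is a constant multiple of $\int\hat\kappa(t/T_{K_*})\sin(t\sigma)\,dt/t$. So the functions $1$ and $\Sigma_{K_*}$ contribute $O(h^\infty)$ to (14).

By (12) again, only the pairs of indices which are both larger than $K$ matter in the contribution of $\theta_K$. With $v_{>K}=\sum_{K'>K}v_{K'}$, it therefore suffices to prove
$$\sum_{1/2\le K<K_*}\big\||\theta_K|^{1/2}(\mathsf A')\,v_{>K}\big\|^2\le Ch^2|\log h|,\tag{16}$$
and the same estimate for $\mathsf A$ and $u$. The two proofs are identical.

*Step 2: almost orthogonality.* Let $\beta$ be a real Schwartz function with $\beta(0)=1$ and $\hat\beta$ supported in $[-\frac12,\frac12]$. Set $\beta_K=\beta(T_K\,\cdot)$ and $w=\sum_K\beta_K(\mathsf A')v_K$.

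The Fourier transform of $\beta_K\beta_{K'}$ is supported in the range of (12). By Proposition 3.1 and the Cauchy–Schwarz inequality, the joint spectral measure of $u_K$ and $u_{K'}$ has density $O((KK')^{-1/2})$. Finally $\int|\beta_K\beta_{K'}|\le Ch^2\min(K,K')$. Hence
$$\|w\|^2\le Ch^2\sum_{K,K'}\frac{\min(K,K')}{(KK')^{1/2}}\le Ch^2|\log h|.$$
Since $\sum|\theta_K|\le C$, the estimate (16) holds with $w$ in place of $v_{>K}$.

*Step 3: the difference.* We have
$$v_{>K}-w=\sum_{K'>K}(1-\beta_{K'})(\mathsf A')v_{K'}-\sum_{K'\le K}\beta_{K'}(\mathsf A')v_{K'}.$$
Recall that $T_K/T_{K'}=K'/K$. By (15),
$$|\theta_K|^{1/2}|1-\beta_{K'}|\le\frac{C\,K/K'}{1+T_{K'}|\sigma|}\quad(K'>K),\qquad|\theta_K|^{1/2}|\beta_{K'}|\le\frac{C\,(K'/K)^{1/2}}{1+T_{K'}|\sigma|}\quad(K'\le K).$$
By (13), $\|(1+T_{K'}|\mathsf A'|)^{-1}v_{K'}\|\le Ch$. Summing two geometric series, we get
$$\big\||\theta_K|^{1/2}(\mathsf A')(v_{>K}-w)\big\|\le Ch.$$
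There are $O(|\log h|)$ values of $K$, so (16) follows. ∎

Corollary 1.2 is Theorem 1.1 for the third example, where $\sum_kN_k(x,\lambda)=2\pi N(y,\lambda)$.

## 5 Proof of Theorem 1.3

Let $\operatorname{dist}$ be the Carnot–Carathéodory distance. We will show that there is $a>0$ such that, for $F$ supported in $[\frac12,2]$,
$$\int_Y|F(h^2\Delta)(y',y)|\,\big(1+h^{-1}\operatorname{dist}(y',y)\big)^a\,d\mu(y')\le C\|F\|_{H^\gamma}.\tag{17}$$
This contains the first assertion. For $h$ bounded from below, only finitely many eigenvalues are involved and (17) is clear. So we assume that $h$ is small.

### 5.1 Localisation of the model waves

**Lemma 5.1.** *Let $a>0$ and $|t|\le T$, where $T\ge1$ is a power of two.*

1. *If $K<K_*$, $K\le CT$ and $T\le T_K$, then $w=e^{-itP_h}u_K$ is $O(T^{-\infty})$ in $L^1(\langle q\rangle^adq)$ outside*
$$\mathcal B_K=\{\langle q\rangle\le T^{1+a},\ |s|\le KT^{1+a}\}.$$
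2. *If $T\le K_*$, the same holds for $e^{-itP_h}u_{\ge T}$ outside $\{\langle q\rangle\le T^{1+a}\}$.*

*Proof.* In both cases (6) and (8) give $\|\langle q\rangle^Nw\|\le CT^N$ for all $N$. By the Cauchy–Schwarz inequality, this settles the region $\langle q\rangle\ge T^{1+a}$ and proves the second assertion.

For the first assertion, (6) and (8) also give $\|D^Nw\|\le CT^N$. Since $x\cdot\partial_x=\sum x_jX_j$, an integration by parts yields
$$\|(x\cdot\partial_x)^Nw\|^2\le C\|w\|_{2N}\|\langle q\rangle^{2N}w\|\le CT^{2N}.$$
The dilations in $x$ and in $s$ commute, so $\|(s\partial_s)^Nw\|\le CT^N$.

Let $\sigma$ be the variable dual to $s$, and let $\varphi(\sigma)=1-\phi(6K\sigma)$. By Proposition 3.3, $w=\varphi(Z)w+O(h^\infty)$, and this error is $O(T^{-\infty})$ because $T\le h^{-2}$. Since $|\sigma|^{-1}\le6K$ on the support of $\varphi$,
$$\|s^N\varphi(Z)w\|=\|\partial_\sigma^N(\varphi\hat w)\|\le CK^N\sum_{j\le N}\|(\sigma\partial_\sigma)^j\hat w\|\le C(KT)^N.$$
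So $w$ is $O(T^{-\infty})$ in $L^2(|s|\ge KT^{1+a})$, and the assertion follows. ∎

### 5.2 The kernel estimate

Write $F=\sum_TF_T$, where $T\ge1$ runs over the powers of two, $\hat F_T$ is supported in $[-T,T]$, and $\|F_T\|_{L^2}\le CT^{-\gamma}\|F\|_{H^\gamma}$. Since $F=F\psi$, the columns of $F(h^2\Delta)(\cdot,y)$ are of the form
$$h^{-Q/2}\sum_T\sum_KF_T(h^2\Delta)v_K.$$
Let $\|\cdot\|_*$ be the weighted $L^1$ norm of (17). Note that $h^{-Q/2}\|\iota w\|_*\le C\|\langle q\rangle^aw\|_{L^1(\mathbb H)}$. We fix $T$ and distinguish three kinds of terms.

*Terms with $T>T_K$.* Here $T\ge\epsilon/h$. By (13) and Bernstein's inequality, $\|F_T(h^2\Delta)v_K\|^2\le Ch^2T\|F_T\|_{L^2}^2$. Since $Y$ has finite volume,
$$h^{-Q/2}\|F_T(h^2\Delta)v_K\|_*\le Ch^{-n-a}T^{1/2}\|F_T\|_{L^2}\le CT^{d/2+a}\|F_T\|_{L^2}.$$

*Terms with $T\le T_K$, $K<K_*$ and $K\le CT$.* By Proposition 3.4, we may replace $F_T(h^2\Delta)v_K$ by $\iota F_T(P_h)u_K$. By Lemma 5.1, we may restrict to $\mathcal B_K$. Both errors are $O(T^{-\infty})\|F_T\|_{L^2}$.

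The volume of $\mathcal B_K$ is $O(KT^{(1+a)d})$. By Proposition 3.1, $\|F_T(P_h)u_K\|\le CK^{-1/2}\|F_T\|_{L^2}$. In the Cauchy–Schwarz inequality the powers of $K$ cancel, and we get the bound $CT^{d/2+Ca}\|F_T\|_{L^2}$.

*The tail.* If $T>T_{K_*}$, every $K$ satisfies $K\le CT$, so all the terms have been treated. If $T\le T_{K_*}$, then $T\le K_*$ because $\epsilon\le\frac14$. In this case we treat the indices $K<T$ as above and the indices $K\ge T$ together.

Proposition 3.4 applies to each of the latter, so we are led to $F_T(P_h)u_{\ge T}$. Its $L^2$ norm is $O(T^{-1/2})\|F_T\|_{L^2}$. By Lemma 5.1 it is concentrated in a set of volume $O(T^{(1+a)Q})$. Since $Q-1=d$, we get the same bound again.

For each $T$ we have used $O(1+\log T)$ terms. So the left side of (17) is at most
$$C\sum_T(1+\log T)\,T^{d/2+Ca-\gamma}\|F\|_{H^\gamma},$$
which converges for small $a$. This proves (17).

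### 5.3 The weak type estimate

For a scalar sub-Laplacian, $(Y,\operatorname{dist},\mu)$ is doubling and the heat kernel has Gaussian upper bounds [JS]. We use the following theorem of Duong and McIntosh [DM], as in [DOS]. In this situation, $F(\Delta)$ is of weak type $(1,1)$ provided $F$ is bounded and
$$\sup_{R>0,\ y\in Y}\int_{\operatorname{dist}(y',y)\ge R}\big|F(\Delta)(1-e^{-R^2\Delta})(y',y)\big|\,d\mu(y')<\infty.$$

The hypothesis on $F$ does not depend on the choice of $\eta$, so we may assume that $\sum_j\eta(2^jE)=1$ for $E>0$. For $h^2=2^j$, the function $\eta(E)F(E/h^2)(1-e^{-R^2E/h^2})$ has $H^\gamma$ norm $O(\min(1,R^2/h^2))$. By (17), the integral above is at most
$$C\sum_{h^2\in2^{\mathbb Z}}\min(1,R^2/h^2)\,(1+R/h)^{-a}\le C'.$$
The $L^p$ bounds follow by interpolation and duality. ∎

## 6 Degenerate fields

We prove Theorem 1.4. The idea is that the density of states of a constant magnetic field oscillates very fast near the curved hypersurface where the field degenerates.

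### 6.1 The group

Let $E=\mathbb R^{2n}\times\mathbb R^2$ be Euclidean, with $\omega_0$ the standard symplectic form of the first factor and $y_1,y_2$ the coordinates of the second. Let $\mathcal M$ be the space of two-forms
$$\omega=\tau\omega_0+a\wedge dy_1+b\wedge dy_2+e\,dy_1\wedge dy_2,\qquad\tau,e\in\mathbb R,\quad\nu=(a,b)\in\mathbb R^{4n},$$
where $a,b$ are linear forms on $\mathbb R^{2n}$.

Let $\mathbb G=E\times\mathcal M^*$ be the step two Carnot group with bracket $\langle\omega,[p,p']\rangle=\omega(p,p')$. Its dimension is $6n+4$. Let $\Delta=-\frac12\sum X_j^2$ for an orthonormal basis of $E$. The Fourier transform along $\mathcal M^*$ turns $\Delta$ into the magnetic Laplacians $\Delta_\omega$ of $E$ with constant field $\omega$.

Let $0\le\psi\in C_c^\infty(\frac n2+\frac14,\frac n2+\frac34)$ be nonzero, and set $F(\lambda)=e^{iT\lambda}\psi(\lambda)$. Let $\mathcal K$ be the convolution kernel of $F(\Delta)$. By Hulanicki's theorem [Hu], the map sending a Schwartz function to its kernel is continuous from $\mathcal S(\mathbb R)$ to $\mathcal S(\mathbb G)$.

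In particular $\mathcal K=\mathcal K*\Phi$ for a Schwartz function $\Phi$ independent of $T$. So the restriction of $\mathcal K$ to $\{0\}\times\mathcal M^*$ has $L^1$ norm at most $C\|\mathcal K\|_{L^1}$. The Fourier transform of this restriction is the density of states $\rho(\omega)=F(\Delta_\omega)(0,0)$. Taking $\tau=1$ from now on, we get
$$\rho(\nu,e)=\int k(u,w)\,e^{-i(\nu\cdot u+ew)}\,du\,dw,\qquad\|k\|_{L^1}\le C\|\mathcal K\|_{L^1}.\tag{18}$$

### 6.2 The density of states

For $(\nu,e)$ near $0$, the form $\omega$ has $n$ frequencies $B_1,\dots,B_n$ close to $1$, and one small frequency. The functions $\Lambda=\frac12\sum B_i$ and $\Pi=\prod B_i$ are smooth, since this group of frequencies is isolated.

The Pfaffian of $\omega$ is $e-\mathsf q(\nu)$, where $\mathsf q(\nu)$ is the symplectic pairing of $a$ and $b$. This is a non degenerate quadratic form on $\mathbb R^{4n}$. So the small frequency is $|\beta|$, where $\beta=(e-\mathsf q(\nu))/\Pi$ is smooth and $\partial_e\beta$ is close to $1$.

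Assume $\beta>0$. By the choice of $\psi$, only the lowest Landau level of the first $n$ oscillators contributes to $\rho$. Landau's formula and Poisson summation give
$$(2\pi)^{n+1}\rho=\Pi\beta\sum_{j\in\mathbb Z}F\big(\Lambda+\beta(j+\tfrac12)\big)=\Pi\sum_{p\in\mathbb Z}(-1)^pe^{2\pi ip\Lambda/\beta}\,\hat\psi\Big(\frac{2\pi p}\beta-T\Big).$$

The level set $\beta=2\pi/T$ is a graph $e=e_T(\nu)$, and $e_T\to\mathsf q$ in $C^\infty$ as $T\to\infty$. Let $\Lambda_T$ and $\Pi_T$ be the restrictions of $\Lambda$ and $\Pi$ to this graph. On it,
$$(2\pi)^{n+1}\rho=-\Pi_T\,e^{iT\Lambda_T}\hat\psi(0)+O(T^{-\infty}).$$

Let $\varsigma=C_0T^{-2}$. On the graphs $e=e_T(\nu)+j\varsigma$, with $1\le j\le4n$, we have $|2\pi/\beta-T|\ge C_0/(8\pi)$ for large $T$. So $\rho$ is as small as we wish on these graphs if $C_0$ is large.

Choose a nonzero $\chi\ge0$ in $C_c^\infty(\mathbb R^{4n})$, supported in a small ball about $0$. Fixing $C_0$ large, we conclude that
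$$I=\sum_{j=0}^{4n}(-1)^j\binom{4n}j\int\chi(\nu)\,e^{-iT\Lambda_T(\nu)}\rho(\nu,e_T(\nu)+j\varsigma)\,d\nu$$
satisfies $|I|\ge c>0$ for large $T$.

### 6.3 Conclusion

By (18),
$$|I|\le C\|\mathcal K\|_{L^1}\ \sup_{u,w}\ |1-e^{-i\varsigma w}|^{4n}\,\Big|\int\chi(\nu)\,e^{-i(T\Lambda_T(\nu)+\nu\cdot u+we_T(\nu))}d\nu\Big|.$$

Let $C_1$ be a large constant. For $|w|\le C_1T$, the factor $|1-e^{-i\varsigma w}|^{4n}$ is $O(T^{-4n})$.

For $|w|\ge C_1T$, the Hessian of the phase divided by $w$ is close to that of $\mathsf q$, and its higher derivatives are bounded. By stationary phase the integral is $O(|w|^{-2n})$, uniformly in $u$. Moreover
$$\min(2,\varsigma|w|)^{4n}|w|^{-2n}\le C\varsigma^{2n}=O(T^{-4n}).$$
Therefore $\|\mathcal K\|_{L^1}\ge cT^{4n}$.

We have $\|F\|_{H^\gamma}\le CT^\gamma$, and a dilation brings the support of $\psi$ into $[\frac12,2]$. So the first assertion of Theorem 1.3 fails for $\gamma<4n$.

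By Hulanicki's theorem there is $N$ such that $\mathcal K$ has bounded $L^1$ norm outside a ball of volume $T^N$. With $1/p+1/p'=1$, we deduce
$$cT^{4n}\le C+T^{N/p'}\|\mathcal K\|_{L^p}\le C+CT^{N/p'}\|F(\Delta)\|_{L^p\to L^p}.$$
So if $\gamma<4n$ and $p$ is close to $1$, the norm $\|F\|_{H^\gamma}$ does not control $\|F(\Delta)\|_{L^p\to L^p}$. By the closed graph theorem, the second assertion fails as well. ∎

## 7 Miscellaneous proofs

*Proof of Lemma 2.1.* We show by induction on the even integer $m\ge0$ that
$$\|u\|_{m+1}\le C\|(P+1)u\|_{m-1}.$$
For $m=0$ this is coercivity. Let $m\ge2$ and $|I|=m$. Each term of $[P,X^I]$ either has order at most $m+1$ in the $X_j$, or is an operator of order $m$ composed with $Z$. Coercivity applied to $X^Iu$ therefore gives
$$\|u\|_{m+1}\le C\big(\|(P+1)u\|_{m-1}+\|Zu\|_{m-1}+\|u\|_m\big).$$
Since $Z$ and $[P,Z]$ have order two, the induction hypothesis gives
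$$\|Zu\|_{m-1}\le C\|(P+1)Zu\|_{m-3}\le C\big(\|(P+1)u\|_{m-1}+\|u\|_{m-1}\big).$$
The term $\|u\|_m$ is absorbed by interpolation between $S^{m-1}$ and $S^{m+1}$. The term $\|u\|_{m-1}$ is bounded by the induction hypothesis.

The map $P+1:S^{m+1}\to S^{m-1}$ is onto for $P=-\sum_{j\ge1}X_j^2$, by [Fo]. Admissible operators form a convex set, so it is onto in general, by the continuity method. Negative indices follow by duality. This proves the equivalence of norms and the case $l=0$.

Let $\varpi=\langle q\rangle/(1+\varepsilon\langle q\rangle)$. The operator $[P,\varpi^l]\varpi^{1-l}$ has order one, with coefficients bounded uniformly in $\varepsilon\in(0,1]$. We conclude by induction on $l$ from
$$\varpi^l(P-z)^{-1}=(P-z)^{-1}\varpi^l+(P-z)^{-1}[P,\varpi^l](P-z)^{-1},$$
letting $\varepsilon\to0$. ∎

*Proof of Lemma 2.2.* Let $u_t=e^{-itH}u$ and $B_t=(B-b-at)/R$. For $p\in[0,1]$, set
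$$m(p)=\sup_{0\le t\le R^{3/2}}\|1(B_t\le-p)u_t\|.$$
Given $p<p'$, choose a smooth function $\vartheta$ equal to $1$ on $(-\infty,-p']$ and to $0$ on $[-\frac{p+p'}2,\infty)$, with $\vartheta'=-\eta^2$ and $\eta\in C_c^\infty(\mathbb R)$.

If $\Theta$ is $B$-smooth and $f'\in C_c^\infty(\mathbb R)$, Fourier inversion gives
$$[\Theta,f(B_t)]=R^{-1}f'(B_t)[\Theta,B]+O(R^{-2}).$$
Therefore, with $w=\eta(B_t)u_t$,
$$\frac d{dt}\langle\vartheta(B_t)u_t,u_t\rangle=-\frac1R\langle(i[H,B]-a)w,w\rangle+\langle\mathcal Eu_t,u_t\rangle,\qquad\|\mathcal E\|\le CR^{-2}.$$
By (5), we may multiply $\mathcal E$ on both sides by $1(B_t\le-p)$, at the cost of $O(R^{-\infty})$.

Since $Gu_t=u_t$, we have $w-Gw=[\eta(B_t),G]u_t$. In the same way, this vector has norm at most $CR^{-1}m(p)+O(R^{-\infty})$. As $G(i[H,B]-a)G\ge0$, the derivative above is at most $CR^{-2}m(p)^2+O(R^{-\infty})$. Integrating,
$$m(p')^2\le\|1(B\le b)u\|^2+CR^{-1/2}m(p)^2+O(R^{-\infty}).$$
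Start from $m(0)\le1$ and iterate $4N$ times to bound $m(1)$. ∎
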